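\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\poly}{\mathsf{poly}}
\newcommand{\ED}{\mathsf{ED}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bit}{\{0,1\}}
\newcommand{\col}{\mathsf{col}}
\newcommand{\seg}{\mathsf{seg}}
\newcommand{\occ}{\mathsf{occ}}
\newcommand{\name}{\mathsf{name}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\D}{\mathcal{D}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{construction}[lemma]{Construction}

\title{Optimal Deterministic Document Exchange,\\ and Binary Codes for Edit Errors with Order-Optimal Redundancy}
\author{Claude}
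\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In document exchange, Alice holds an $n$-bit string $x$, Bob holds a string within edit distance $k$ of $x$, and Alice sends one message from which Bob must reconstruct $x$. At least $k\log\frac nk$ bits are needed. Haeupler matched this bound up to a constant factor with a randomized protocol. The best efficient deterministic protocols, due to Cheng, Jin, Li and Wu and to Haeupler, send $O(k\log^2\frac nk)$ bits. We close the gap with the following results.
\begin{enumerate}
\item A deterministic polynomial-time protocol with sketch size $O(k\log\frac nk)$, for all binary strings and all $k\le n/2$.
\item Explicit systematic binary codes that correct $k$ insertions and deletions with redundancy $O(k\log\frac nk)$. In particular, an $\eps$ fraction of such errors can be corrected efficiently at rate $1-O(\eps\log\frac1\eps)$.
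\end{enumerate}
Both bounds are optimal up to absolute constants. The proof has two main new ingredients. One is an encoding of the frequent substrings of a string that changes in only $O(1)$ places under an edit. The other is a procedure, based on monotone expanders, that reconciles such encodings when the alignment of the two strings is unknown.
\end{abstract}

\section{Introduction}

The edit distance $\ED(x,y)$ is the least number of insertions and deletions that turn $x$ into $y$. A substitution counts as two operations, which affects only constants below. We consider two problems about this metric.

\begin{itemize}
\item \emph{Document exchange.} Alice has $x\in\bit^n$ and Bob has $y$ with $\ED(x,y)\le k$. Both know $n$ and $k$. Alice computes a sketch of $x$, and Bob must compute $x$ from the sketch and $y$.
\item \emph{Error correcting codes.} An $n$-bit message must be encoded so that it survives any $k$ insertions and deletions. The redundancy is the codeword length minus $n$.
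\end{itemize}

All $\binom nk$ strings of weight $k$ are at distance $k$ from $0^{n-k}$, so a deterministic sketch needs at least $k\log\frac nk$ bits. Sphere packing gives the same order of redundancy for codes \cite{Lev}. Greedy arguments attain both bounds up to constants, but not in polynomial time.

\paragraph{Document exchange.} Orlitsky \cite{Orl} showed that short sketches exist and asked for efficient ones. Irmak, Mihaylov and Suel \cite{IMS} gave a randomized protocol with sketch size $O(k\log\frac nk\log n)$. Further randomized protocols appeared in \cite{Jow,CGK,BZ}, and Haeupler \cite{Hae} reached the optimal $O(k\log\frac nk)$. His guarantee requires $y$ to be independent of Alice's random bits.

Belazzougui \cite{Bel} gave the first efficient deterministic protocol, with sketch size $O(k^2+k\log^2n)$. Cheng, Jin, Li and Wu \cite{CJLW} and, independently, Haeupler \cite{Hae} improved this to $O(k\log^2\frac nk)$. To our knowledge this has remained the best bound for general $k$. Sketch size $O(k\log n)$ is achieved in \cite{CJLW} when $x$ is uniformly random, and the optimal bound for all strings and all $k$ is posed there as an open problem.

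\paragraph{Error correcting codes.} Schulman and Zuckerman \cite{SZ} constructed efficient asymptotically good codes for edit errors. At high rates, the protocols of \cite{CJLW,Hae} give redundancy $O(k\log^2\frac nk)$, hence rate $1-O(\eps\log^2\frac1\eps)$ for an $\eps$ fraction of errors. A non-systematic code in \cite{CJLW} has redundancy $O(k\log n)$, which is of optimal order for $k\le n^{1-\Omega(1)}$.

A separate line of work, including \cite{BGZ,SB}, studies the coefficient of $\log n$ when $k$ is fixed. Explicit codes now reach $(2k+o(1))\log n$ \cite{BWHV,GSY,XC}, and En Gad \cite{EG} proved that $(2k-1+o(1))\log n$ is possible for $k\ge2$. These constructions are polynomial-time for fixed $k$. We do not improve their constants. Our subject is the order of growth, uniformly in $k$.

\subsection{Our results}

\begin{theorem}\label{thm:main}
For all $n$ and $1\le k\le n/2$ there is a one-message deterministic protocol for document exchange on $\bit^n$ with sketch size $O(k\log\frac nk)$. Alice and Bob run in time $\poly(n)$.
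\end{theorem}

The hidden constant and the exponent of the running time are absolute. For $k>n/2$ Alice may send $x$ itself, so the optimal order is achieved for every $k$. A standard reduction gives codes.

\begin{theorem}\label{thm:code}
For all $n$ and $1\le k\le n/2$ there is a systematic binary code with message length $n$ and codeword length $n+O(k\log\frac nk)$ that corrects $k$ edit errors. Construction, encoding and decoding are deterministic and take time $\poly(n)$.
\end{theorem}

\begin{corollary}\label{cor:rate}
For every sufficiently small $\eps>0$ there is an explicit family of binary codes of rate $1-O(\eps\log\frac1\eps)$ that efficiently corrects an $\eps$ fraction of edit errors.
\end{corollary}

\subsection{Overview of the techniques}

The protocols in \cite{IMS,CJLW,Hae} halve the block length $\log\frac nk$ times. Their deterministic versions protect the hash values of each level by a sketch for $O(k)$ Hamming errors, and each such sketch costs $\Theta(k\log\frac nk)$ bits. Our protocol uses only a constant number of these sketches. We cut $x$ into blocks of length $m=\poly(n/k)$, so that each edit may cost $O(\log m)$ bits.

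\paragraph{Reconciling Lipschitz maps.} Suppose that a map assigns to each word a set of $O(\log m)$-bit features, and that one edit changes $O(1)$ features. If Bob knew which part of $y$ corresponds to each block, one Hamming sketch would give him the features of all blocks. This is set reconciliation \cite{MTZ}. But he does not know the correspondence, and it can drift far in a region with many errors.

We let Alice hash a sample of the features into $O(k)$ parity bits. Bob improves his alignment by a step resembling the bit flipping of Sipser and Spielman \cite{SS}. The sampling rate then doubles, and there are $O(\log\frac nk)$ such levels. The hashing must behave well for exponentially many alignments. We route features along a \emph{monotone} expander \cite{BY}, so that violations form monotone chains and Alice can avoid long chains by dynamic programming.

\paragraph{Segmenting a repetitive string.} For a random string, \cite{CJLW} cuts at occurrences of a fixed pattern and names each piece by its prefix. This fails for repetitive strings. We first give Bob a dictionary of frequent patterns, and then cut at the minimal patterns outside the dictionary. The patterns come from a locally consistent parsing in the style of \cite{CV,SV,MSU}.

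An edit changes pattern counts on all $\log m$ levels of the parsing. However, the affected patterns lie on $O(1)$ nested chains, and counts decrease along a chain. We make the frequency threshold \emph{increase} with the level, so only $O(1)$ affected patterns are near their thresholds. We also reveal the description of a pattern one bit at a time as its count grows. The resulting encoding of the dictionary is Lipschitz.

Each segment label now occurs only $\poly(\log m)$ times. As in reconciliation by overlapping substrings \cite{ACT}, the order of the segments is a walk in a graph. We describe it by listing the successors of each label. These lists are short, and a second use of the same segmentation transmits them.

\paragraph{Filling in the segments.} At this point Bob knows all but $O(k)$ segments, and each segment consists of $O(\log^2m)$ dictionary pieces. We split each segment into about $\log^{1/4}m$ children and repeat twelve times. The large branching factor, the packed short fingerprints, and the use of separate hash functions for small and large shifts follow Stage II of \cite{CJLW}, which builds on synchronization strings \cite{HS}. The new difficulty is that Bob does not know where the children begin. We cut at positions divisible by large powers of two, which leaves him only $\poly(\log m)$ candidates.

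\paragraph{Organization of this paper.} Section~\ref{sec:prelim} collects the tools we cite. Section~\ref{sec:rec} reconciles Lipschitz maps and Section~\ref{sec:seg} constructs the segmentation. Section~\ref{sec:prot} proves Theorem~\ref{thm:main}, and Section~\ref{sec:code} derives the codes. Section~\ref{sec:open} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Logarithms are in base two and $[N]=\{1,\dots,N\}$. Positions in a word start at $0$, and $w[a,b)$ is the substring at positions $a,\dots,b-1$. Let $M$ be the power of two with $n/k\le M<2n/k$, and put
\[
m=M^{C_0},\qquad \lambda=\log m=O(\log\tfrac nk),\qquad N=\lceil n/m\rceil\le k .
\]
Here $C_0$ is a large absolute integer, chosen last. Since $M\ge2$, we may assume that $m$ exceeds any absolute constant and that $M\le m^{1/100}$. We cut $x$ into \emph{blocks} $x_1,\dots,x_N$ of length $m$, the last possibly shorter. Whenever a choice is not unique, the lexicographically first one is taken.

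\subsection{Edit distance}

Let $\ED(z,z')=e$ and fix an optimal alignment. We use two immediate facts.

First, any factorization $z=z_1\cdots z_r$ induces one $z'=z_1'\cdots z_r'$ with $\sum_j\ED(z_j,z_j')\le e$. Empty factors are allowed. Second, call an interval of $z$ \emph{touched} if it contains a deleted symbol or has an insertion in its interior. At most $e$ members of a disjoint family of intervals are touched. An untouched interval is copied to $z'$ with its start moved by at most $e$.

\begin{definition}
A map $\Phi$ from words of bounded length to finite sets is \emph{$\Lambda$-Lipschitz} if $|\Phi(w)\sd\Phi(w')|\le\Lambda\cdot\ED(w,w')$ for all $w,w'$. It is \emph{Lipschitz} if $\Lambda$ is an absolute constant. The elements of $\Phi(w)$ are called \emph{features}.
\end{definition}

It suffices to check this for words at distance one, since deletions can be done before insertions.

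\subsection{Almost $\kappa$-wise independence}

\begin{theorem}[\cite{AGHP}]\label{thm:hash}
Let $\kappa b=O(\log\mu)$ and $\eta=\mu^{-O(1)}$. There is a family of functions from strings of at most $\mu^{O(1)}$ bits to $\bit^b$, indexed by seeds of $O(\log\mu)$ bits and computable in time $\poly(\mu)$, such that the values on any $\kappa$ distinct inputs are within statistical distance $\eta$ of uniform.
\end{theorem}

This is the almost $\kappa b$-wise independent generator of \cite{AGHP}, read as a table of function values. We call it a \emph{$(\kappa,b)$-hash}. We always take $\eta$ to be a sufficiently small inverse polynomial, in particular $\eta\le2^{-\kappa b}$. Unless stated otherwise, $\mu=m$.

\subsection{Monotone expanders}

A partial map on $[N]$ is \emph{increasing} if it is strictly increasing on its domain. See \cite{DW} for background on the following theorem.

\begin{theorem}[\cite{BY}]\label{thm:BY}
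There are constants $d_0$ and $c_0>0$ such that, for all sufficiently large $N$, one can construct in polynomial time $d_0$ increasing partial maps on $[N]$ under which the images of any $V\subseteq[N]$ with $|V|\le N/2$ together cover at least $(1+c_0)|V|$ points.
\end{theorem}

For bounded $N\ge2$, the maps with one-point domains have the same property.

\begin{corollary}\label{cor:exp}
For $N\ge2$ one can construct increasing partial maps $(\psi_a)_{a\in A}$ on $[N]$ with $|A|\le M^{O(1)}$, and a power of two $d$, with the following properties. Every $i$ lies in the domain of exactly $d$ maps. The matrix $Q_{v,i}=\frac1d|\{a:\psi_a(i)=v\}|$ is symmetric and stochastic, and its nontrivial eigenvalues lie in $[0,1/M]$.
\end{corollary}

\begin{proof}
List the maps of Theorem~\ref{thm:BY} and their inverses. Add empty maps until the length of the list is a power of two and at least half of its maps are empty. Consider the walk that picks a map from the list, applies it if it is defined, and otherwise stays put. This walk is symmetric and lazy and has constant conductance, so by Cheeger's inequality it has a constant spectral gap. Let $Q$ be its $t$-step matrix for a suitable $t=O(\log M)$. An index $a$ records the $t$ maps picked and, for each one, whether it was applied. Then $\psi_a$ is a composition of increasing partial maps.
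\end{proof}

By the choice of $C_0$ we may assume $d\le|A|\le m^{1/100}$.

\subsection{Error correcting codes}

The next lemma is the usual consequence of algebraic geometry codes, also used in \cite{CJLW,Hae}. We indicate how to obtain all parameters.

\begin{lemma}[Hamming sketch]\label{lem:ham}
A vector of $U$ symbols of $b$ bits has a sketch of $O(t(b+\log(2+U/t)))$ bits from which it can be recovered, given any vector that differs from it in at most $t$ coordinates. Both algorithms are deterministic and take time $\poly(U,b)$.
\end{lemma}

\begin{proof}
If $U\le12t$, send the vector. Otherwise let $r$ be the least power of two with $r\ge U/t+1$. It suffices to find a linear code over $\mathbb F_{r^2}$ with length at least $U$, with $O(t)$ parity checks, and with a decoder for $t$ errors. We then split the symbols into field elements and send syndromes.

For $t\le r$ use a Reed--Solomon code. Otherwise let $r^{j-1}<t\le r^j$. The $j$-th field $L_j$ of the Garcia--Stichtenoth tower \cite{GS} has genus at most $r^j$ and $r^j(r-1)$ explicit rational places. Generator matrices of its one-point codes are computable in polynomial time \cite{Shum}. The extension $L_j/L_{j-1}$ is Galois of degree $r$, these places split completely in it, and the place at infinity is totally ramified.

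Choose a subgroup $H$ of the Galois group with $t\le r^j/|H|<2t$. The fixed field of $H$ has at least $t(r-1)\ge U$ evaluation places, and genus at most $2t+1$ by the Hurwitz formula. Its one-point codes of degree below the length are the $H$-invariant subcodes of one-point codes of $L_j$, so linear algebra finds them. Take the dual of the one-point code of degree $8t+3$. The basic algorithm of \cite{SkV} corrects $t$ errors in this code, using only these generator matrices.
\end{proof}

\begin{theorem}[\cite{SZ}]\label{thm:SZ}
There is an explicit family of binary codes of constant rate that corrects a constant fraction of edit errors, with polynomial-time encoding and decoding.
\end{theorem}

\section{Reconciling Lipschitz maps}\label{sec:rec}

\begin{definition}
A \emph{placement} in a string $z$ is a sequence $\w=(w_1,\dots,w_N)$ of disjoint substrings of $z$, in left-to-right order, each of length at most $m$. The substrings may be empty, and each has a specified start.
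\end{definition}

If $\ED(z,z')\le k$, every placement $\w$ in $z$ has a \emph{shadow}: a placement $\bar\w$ in $z'$ with $\sum_i\ED(w_i,\bar w_i)\le2k$. To obtain it, take the induced factors of $z'$ and truncate them to length $m$.

\begin{theorem}\label{thm:rec}
Let $\Phi_1,\dots,\Phi_N$ be Lipschitz maps on binary words of length at most $m$, which both parties can compute in time $\poly(m)$. In deterministic polynomial time, Alice can send $O(k\lambda)$ bits with the following effect.
\begin{enumerate}[label=(\alph*)]
\item Bob finds a placement $\w$ in $y$ with $\sum_i|\Phi_i(x_i)\sd\Phi_i(w_i)|=O(k)$.
\item If all features have $O(\lambda)$ bits, Bob learns every $\Phi_i(x_i)$.
\end{enumerate}
\end{theorem}

\subsection{Choosing seeds}

The next lemma plays the role of the self-matching property in \cite{CJLW,Hae}.

\begin{lemma}\label{lem:chain}
Give each $i\in[N]$ a seed of $O(\lambda)$ bits. Suppose there are at most $m$ types, and for each type, each $i$, and each $q,q'\in\{0,\dots,n\}$ there is an event $\mathcal B(i,q,q')$. Suppose the event depends only on seed $i$, has probability at most $m^{-10}$, and can be tested in time $\poly(n)$. A \emph{chain} is a sequence of events of one type that all occur, in which $i$ strictly increases and $q,q'$ do not decrease. Then in time $\poly(n)$ one can find seeds for which every chain has fewer than $k/m^2$ events.
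\end{lemma}

\begin{proof}
Let $r=\lceil k/m^2\rceil$, so $n/r\le Mm^2$. Each type has at most $\binom{n+r}r^3\le(e(1+Mm^2))^{3r}\le m^{7r}$ potential chains of length $r$. For independent uniform seeds, the expected number of chains of length $r$ is therefore at most $m\cdot m^{7r}m^{-10r}<1$. After some seeds are fixed, the conditional expectation is a sum, over potential chains, of products of probabilities of single events. Dynamic programming over the length and last event of a chain computes it exactly. Fix the seeds one by one without increasing it.
\end{proof}

\subsection{Construction}

Let $\Lambda$ be the Lipschitz constant. If $N=1$, the first $\min(m,|y|)$ bits of $y$ satisfy (a). So assume $N\ge2$, which gives $Nm\le2n\le2kM$. Let $c\ge2\Lambda$ be the constant in Lemma~\ref{lem:pseudo} below, and let $D$ be the least power of two with $R:=ND\ge1000ck$. The proof of that lemma uses only the bound $D\ge k/N\ge m/(2M)$, so this choice is not circular.

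We write a feature $f$ of block $i$ as $(i,f)$. Each block $i$ has a $(160,\log(dM))$-hash. It assigns to $f$ a \emph{rank} in $[M]$ and a \emph{port}, which is one of the $d$ indices $a$ for which $\psi_a(i)$ is defined. Each $v\in[N]$ also has a $(160,\log D)$-hash $\tau_v$. A feature $(i,f)$ with port $a$ is sent to the \emph{counter}
\[
h(i,f)=\bigl(v,\tau_v(a,f)\bigr)\in[N]\times[D],\qquad v=\psi_a(i).
\]
For $\rho\in\{1/M,2/M,4/M,\dots,1\}$, a feature is \emph{$\rho$-sampled} if its rank is at most $\rho M$. Let $Y_\rho(\w)$ be the set of $\rho$-sampled $(i,f)$ with $f\in\Phi_i(w_i)$. Let $Y^*_\rho$ be this set for Alice's blocks, and put $E_\rho(\w)=Y_\rho(\w)\sd Y_\rho^*$. The \emph{parity vector} of a set of features records, for each of the $R$ counters, the parity of the number of its elements sent there.

\begin{construction}\label{con:rec}
Alice: choose the seeds as in Lemma~\ref{lem:pseudo}. Send them, together with the parity vector of $Y_\rho^*$ for every $\rho$.

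Bob: start with any placement $\w$ in $y$. For $\rho=1/M,2/M,\dots,1$, do the following.
\begin{enumerate}
\item Add the parity vectors of $Y^*_\rho$ and $Y_\rho(\w)$ to get the parity vector $z$ of $E_\rho(\w)$.
\item For a $\rho$-sampled feature $g$, define $\beta(g)=\mathbf 1[g\in Y_\rho(\w)]\oplus z_{h(g)}$.
\item Replace $\w$ by a placement $\w'$ in $y$ that minimizes $\sum_{g\in Y_\rho(\w')}(-1)^{\beta(g)}$.
\end{enumerate}
\end{construction}

The objective in step 3 is a sum over blocks, so dynamic programming minimizes it.

\subsection{Analysis}

Let $\col(X,X')$ be the number of pairs $(g,g')\in X\times X'$ with $g\ne g'$ and $h(g)=h(g')$.

\begin{lemma}\label{lem:pseudo}
There is a constant $c$, depending only on $\Lambda$, for which Alice can find seeds in polynomial time with the following property. For every $y$ with $\ED(x,y)\le k$, all placements $\w,\w'$ in $y$, and every $\rho$:
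\begin{enumerate}[label=(\roman*)]
\item $\bigl||E_\rho(\w)|-\rho|E_1(\w)|\bigr|\le ck$.
\item There are sets $X,X'$ with $|X\sd E_\rho(\w)|\le ck$ and $|X'\sd E_\rho(\w')|\le ck$ such that
\[
\col(X,X')\le\frac{|X||X'|}R+ck,\qquad \col(X',X')\le\frac{|X'|^2}R+ck .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Delta_i(w)=\{i\}\times(\Phi_i(x_i)\sd\Phi_i(w))$, a set of size at most $2\Lambda m$. Let $\Delta_i^{a,\rho}(w)$ consist of its $\rho$-sampled elements with port $a$. A \emph{window at $q$} is a substring of $x$ that starts at $q$ and has length at most $m$.

\emph{Ports and ranks.} Let $\mathcal U(i,q)$ be the event that, for some window $w$ at $q$, some port $a$ of $i$ and some $\rho$,
\[
\bigl||\Delta_i^{a,\rho}(w)|-\rho|\Delta_i(w)|/d\bigr|>m^{3/4}.
\]
The $80$th central moment of a sum of $O(m)$ independent indicators is $O(m^{40})$. Almost independence changes it by $O(1)$ when $\eta$ is small. So each inequality holds with probability $O(m^{-20})$, and a union bound gives $\Pr[\mathcal U(i,q)]\le m^{-10}$. Alice fixes the block seeds by Lemma~\ref{lem:chain}.

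\emph{Counters.} Suppose $\psi_a(i)=\psi_{a'}(i')=v$. Let $\mathcal P_{a,a'}(v,q,q')$ be the event that, for some windows $w,w'$ at $q,q'$ and some $\rho$, the sets $V=\Delta_i^{a,\rho}(w)$ and $V'=\Delta_{i'}^{a',\rho}(w')$ satisfy
\[
\col(V,V')>|V||V'|/D+m^{3/4}.
\]
This event depends only on $\tau_v$. Consider the sum of $\mathbf1[h(g)=h(g')]-1/D$ over pairs $(g,g')\in V\times V'$ with $g\neq g'$, and expand its $80$th moment for a uniform $\tau_v$. Each term is a multigraph with $80$ edges, and it vanishes if some vertex has degree one. A remaining term has $p\le80$ vertices and $t\le40$ components. Keeping only the factors of a spanning forest bounds it by $(2/D)^{p-t}$ in absolute value. There are $O(m^p)$ terms with $p$ vertices. The moment is thus a sum of $O(1)$ quantities of the form
\[
O\bigl(m^t(m/D)^{p-t}\bigr)=O(m^{40}M^{80}).
\]
Again almost independence changes it by $O(1)$. Markov's inequality gives probability $O(m^{-19})$, and a union bound gives $\Pr[\mathcal P_{a,a'}(v,q,q')]\le m^{-10}$. Alice fixes the seeds of the $\tau_v$ by Lemma~\ref{lem:chain}, with the pairs $(a,a')$ as types.

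\emph{Discarding blocks.} Let $\bar\w,\bar\w'$ be shadows of $\w,\w'$ in $x$, with starts $q_i,q_i'$. Discard block $i$ if $\mathcal U(i,q_i)$ or $\mathcal U(i,q_i')$ occurs. When $\psi_a(i)=\psi_{a'}(i')=v$, discard $i$ and $i'$ if $\mathcal P_{a,a'}(v,q_i,q'_{i'})$ or $\mathcal P_{a,a'}(v,q'_i,q'_{i'})$ occurs. For fixed $(a,a')$, both $i$ and $i'$ increase with $v$, because the maps are increasing. Hence the events that cause discards form $O(|A|^2)$ chains, and only $O(k/m)$ blocks are discarded.

Let $X,X'$ be $E_\rho(\bar\w),E_\rho(\bar\w')$ without the features of discarded blocks. The Lipschitz property shows that they differ from $E_\rho(\w),E_\rho(\w')$ in $O(k)$ elements.

\emph{Counting.} Put $e_i=\rho|\Delta_i(\bar w_i)|$, or $e_i=0$ if $i$ is discarded, and define $e'$ likewise. Put $\theta=Md^2m^{3/4}$. Since $Nm\le2kM$, we have $N\theta=O(k)$. Now
\[
\|e\|_1=\rho|E_1(\w)|\pm O(k),\qquad |X|=\|e\|_1\pm Ndm^{3/4},
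\]
which proves (i). The counters with first coordinate $v$ receive $(Qe)_v\pm dm^{3/4}$ elements of $X$, and $(Qe)_v=O(m)$. The same holds for $X'$ and $e'$. Summing the collision bounds over the $d^2$ pairs of ports at each $v$, and using $m/D\le2M$, gives
\begin{align*}
\col(X,X')&\le\frac{\langle Qe,Qe'\rangle}D+O(N\theta)
\le\frac{\|e\|_1\|e'\|_1}{ND}+\frac{\|e\|_2\|e'\|_2}{M^2D}+O(N\theta)\\
&\le\frac{|X||X'|}R+O(Nm/M)+O(N\theta)=\frac{|X||X'|}R+O(k).
\end{align*}
The same computation applies to $\col(X',X')$.
\end{proof}

\begin{lemma}\label{lem:level}
If $\rho|E_1(\w)|\le52ck$ before level $\rho$ of Construction~\ref{con:rec}, then the new placement satisfies $\rho|E_1(\w')|\le26ck$.
\end{lemma}

\begin{proof}
Write $E=E_\rho(\w)$ and $E'=E_\rho(\w')$. Let $Z$ be the set of $\rho$-sampled features $g$ whose counter contains an odd number of elements of $E\setminus\{g\}$. Then $\beta(g)=\mathbf1[g\in Y_\rho^*]\oplus\mathbf1[g\in Z]$. So Bob's objective at $\w'$ equals $|E'|-2|E'\cap Z|$ plus a term independent of $\w'$. The shadow in $y$ of Alice's blocks is one of the competing placements, and its error set has size at most $2\Lambda k\le ck$. Therefore
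\begin{equation}\label{eq:opt}
|E'|\le ck+2|E'\cap Z|.
\end{equation}

Take $X,X'$ from Lemma~\ref{lem:pseudo}. Then $|X|\le54ck\le R/16$. An element of $X'\cap Z$ either collides with a different element of $X$, or lies in one of the at most $ck$ counters in $h(E\setminus X)$. At most $|X'|/16+ck$ elements are of the first kind. The squared loads of $X'$ on the counters sum to $|X'|+\col(X',X')$. By Cauchy--Schwarz, the number of the second kind is at most
\[
\sqrt{ck\bigl(|X'|+|X'|^2/R+ck\bigr)}\le\Bigl(\frac{|X'|}{16}+4ck\Bigr)+\frac{|X'|}{16}+ck .
\]
Hence $|E'\cap Z|\le\frac3{16}|X'|+7ck\le\frac3{16}(|E'|+ck)+7ck$. With \eqref{eq:opt} this gives $|E'|\le25ck$. Lemma~\ref{lem:pseudo}(i) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
At the start, $|E_1(\w)|/M\le2\Lambda mN/M\le4\Lambda k$. Since $\rho$ doubles at each level, Lemma~\ref{lem:level} applies throughout, and finally $|E_1(\w)|\le26ck$. The seeds take $O(N\lambda)$ bits and the parity vectors take $O(k\log M)$ bits. This proves (a). For (b), Alice adds a Hamming sketch of the indicator vector of $Y_1^*$. This vector has length at most $k\cdot m^{O(1)}$ and Bob knows it up to $O(k)$ errors, so the cost is $O(k\lambda)$.
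\end{proof}

\section{A stable segmentation of arbitrary strings}\label{sec:seg}

In this section $\mu\ge2$ is a power of two, and words have length at most $\mu$ over the alphabet $\{0,\dots,\mu-1\}$. The seed $\sigma$ of a $(2,b)$-hash with $b=5\log\mu$ gives each word $v$ a name, $\name_\sigma(v)$. By a union bound, for every word $u$ some seed gives distinct names to all distinct substrings of $u$. Let $\sigma(u)$ be the first such seed.

Let $F$ be a set of words that contains all letters and is closed under taking substrings. We write $\|v\|_F$ for the least number of words of $F$ whose concatenation is $v$. This number does not increase on passing to a substring, and one edit changes it by at most two.

\begin{theorem}\label{thm:seg}
There are bounds $K(\mu)=O(\log^2\mu)$ and $T(\mu)=O(\log^4\mu)$, and Lipschitz maps $\Psi_\sigma$ with features of $O(\log\mu)$ bits, with the following property. For any word $u$, the data $\sigma(u)$ and $\Psi_{\sigma(u)}(u)$ determine a set $F$ as above, of size $O(\mu^3)$, and a map $\seg$ such that:
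\begin{enumerate}[label=(\alph*)]
\item For every word $w$, $\seg(w)$ is a sequence $(a_0,v_0),\dots,(a_r,v_r)$ with $w=v_0\cdots v_r$, where the labels $a_t$ have $O(\log\mu)$ bits.
\item One edit to $w$ replaces $O(1)$ consecutive terms of $\seg(w)$ by $O(1)$ terms.
\item In $\seg(u)$, each label occurs at most $T(\mu)$ times, and $\|v_t\|_F\le K(\mu)$ for all $t$.
\end{enumerate}
All these objects can be computed in time $\poly(\mu)$.
\end{theorem}

\subsection{Patterns}

Fix any seed $\sigma$. An \emph{item} of a word $w$ consists of a \emph{phrase} $[c,c')$ and a \emph{span} $[c,e)$, where $c<c'\le e$. The span is the part of $w$ that determines the item.

\begin{construction}\label{con:items}
The items of level $0$ have phrase and span $[p,p+1)$, for $0\le p<|w|$. Suppose level $\ell$ has items $1,\dots,r$, where item $j$ has span $[c_j,e_j)$ and its phrase has name $a_j$.
\begin{enumerate}
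\item Let $j_1<\dots<j_s$ be the indices $j<r$ with $a_j\ne a_{j+1}$.
\item Let the color $\chi_t$ be twice the index of the first bit in which $a_{j_t}$ and $a_{j_t+1}$ differ, plus the value of this bit in $a_{j_t}$.
\item \emph{Select} $t\le s-2$ if $\chi_t>\chi_{t+1}<\chi_{t+2}$.
\item For each two consecutive selected indices $t<t'$, create an item of level $\ell+1$ with phrase $[c_{j_t},c_{j_{t'}})$ and span $[c_{j_t},e_{j_{t'+2}+1})$.
\end{enumerate}
\end{construction}

Step 2 is one round of Cole--Vishkin coloring \cite{CV}. There are $2b$ colors, and consecutive colors differ because $a_{j_t+1}=a_{j_{t+1}}$. A sequence of such colors without a local minimum first rises and then falls. So every $4b$ consecutive indices $t\le s-2$ include a selected one.

Selected indices differ by at least two, so no level above $\log\mu$ has items. On each level the phrases are consecutive intervals, and both the starts and the ends of the spans strictly increase. The starts on level $\ell+1$ are among the starts on level $\ell$, and likewise for the ends.

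\begin{lemma}\label{lem:local}
The items of $w[p,q)$ are, after translation by $p$, exactly the items of $w$ with span inside $[p,q)$.
\end{lemma}

\begin{proof}
Use induction on the level. The level-$\ell$ items with span inside $[p,q)$ are consecutive. The new item for $t,t'$ is determined by the level-$\ell$ items $j_t,\dots,j_{t'+2}+1$. Its span lies in $[p,q)$ exactly when all of their spans do.
\end{proof}

A word $v$ is a \emph{pattern of level $\ell$} if it has a level-$\ell$ item whose span is all of $v$. This is then its only item of level $\ell$ or higher, so $v$ determines its level and its phrase. By Lemma~\ref{lem:local}, the items of $w$ correspond bijectively to the occurrences of patterns in $w$. Let $\occ_w(v)$ count the occurrences of $v$, including overlapping ones.

\begin{lemma}\label{lem:nested}
A position $p$ lies in at most $6$ spans of each level. The spans that contain $p$ can be divided into $36$ families, each with at most one span per level, such that within a family a span of lower level is contained in every span of higher level.
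\end{lemma}

\begin{proof}
We prove the first claim by induction. Suppose $p$ lies in $7$ spans of level $\ell+1$. We may take them consecutive, arising from selected indices $t_1<\dots<t_8$. Then $e_{j_{t_2+2}+1}>p$ and $c_{j_{t_7}}\le p$. So $p$ lies in all level-$\ell$ spans with index from $j_{t_2+2}+1$ to $j_{t_7}$. There are at least $t_7-t_2-2\ge8$ of them, a contradiction.

For a level-$\ell$ span $[c,e)$ containing $p$, count the level-$\ell$ starts in $[c,p]$ and the level-$\ell$ ends in $(p,e]$. Each of them belongs to a span containing $p$, so both counts lie in $[6]$. Group the spans by this pair of counts. As the level rises, the sets of starts and ends shrink. So within a group the start can only move left and the end can only move right.
\end{proof}

\begin{lemma}\label{lem:cover}
Suppose distinct substrings of $w$ have distinct names. Then $w$ is a concatenation of $O(\log^2\mu)$ powers of phrases of its items. If $w$ is a pattern of level $\ell\ge1$, items of level below $\ell$ suffice.
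\end{lemma}

\begin{proof}
Consecutive phrases with equal names spell a power of one phrase. Let $U_\ell$ be the interval covered by the phrases of level $\ell$. Since selected indices have gaps $O(b)$, the set $U_\ell\setminus U_{\ell+1}$ consists of $O(b)$ powers of level-$\ell$ phrases. Sum over the levels. For a pattern of level $\ell\ge1$, the interval $U_\ell$ is a single phrase, and for the same reason it consists of $O(b)$ powers of phrases of level $\ell-1$.
\end{proof}

\subsection{The dictionary}

We give each pattern $v$ a \emph{description} of exactly $P=O(\log^3\mu)$ bits, where $P\ge6$. A pattern of level $0$ is described by its letter. A higher pattern is described by the factorization of Lemma~\ref{lem:cover}. For each power we write the exponent and the name of a lower-level pattern in $v$ with that phrase. If two distinct substrings of $v$ share a name, the description is instead all zeros.

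Let $J(w)$ be the set of pairs $(v,j)$ such that $j\in[P]$, $v$ is a pattern of some level $\ell$, and
\[
\occ_w(v)\ge\ell P+j .
\]
Define
\[
\Psi_\sigma(w)=\bigl\{(\name_\sigma(v),\ j,\ \text{bit $j$ of the description of }v):(v,j)\in J(w)\bigr\}.
\]

\begin{lemma}\label{lem:psi}
For every seed $\sigma$, the map $\Psi_\sigma$ is Lipschitz.
\end{lemma}

\begin{proof}
It suffices to treat $J$. Let $w,w'$ be, in either order, the words $w_1aw_2$ and $w_1w_2$, where $a$ is a letter. Occurrences inside $w_1$ or inside $w_2$ are common to both words. Every other occurrence contains position $p=|w_1|$. By Lemma~\ref{lem:nested}, $|\occ_w(v)-\occ_{w'}(v)|\le6$ for each pattern $v$.

Suppose $(v,j)\in J(w)\setminus J(w')$ and $v$ has level $\ell$. Then $v$ has an occurrence in $w$ containing $p$, there are at most $6$ possible $j$, and
\begin{equation}\label{eq:band}
\ell P<\occ_w(v)<(\ell+2)P .
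\end{equation}
Within a family of Lemma~\ref{lem:nested}, the count $\occ_w$ does not increase with the level. So two members of one family that satisfy \eqref{eq:band} have levels differing by at most one. Thus $|J(w)\setminus J(w')|\le36\cdot2\cdot6$.
\end{proof}

Now fix $u$ and $\sigma=\sigma(u)$. The \emph{dictionary} $\D$ is the set of patterns $v$ with $\occ_u(v)\ge(\ell+1)P$, where $\ell$ is the level of $v$. The word $u$ has at most $2\mu$ items, so $|\D|\le2\mu$.

\begin{lemma}\label{lem:dict}
The dictionary can be computed from $\sigma$ and $\Psi_\sigma(u)$.
\end{lemma}

\begin{proof}
Names are injective on the substrings of $u$. So the names that appear with all $P$ values of $j$ are exactly the names of the patterns in $\D$, and we can read off their descriptions. A pattern occurring inside a member of $\D$ has at least as many occurrences and no higher threshold, so it also belongs to $\D$. We can therefore rebuild the patterns in order of level. Construction~\ref{con:items} gives the phrase of each rebuilt pattern.
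\end{proof}

\subsection{Anchors}

An item of a word $w$ is an \emph{anchor} if its pattern is not in $\D$, while the patterns of all other items inside its span are in $\D$. By Lemma~\ref{lem:local}, this depends only on the word in the span.

\begin{proof}[Proof of Theorem~\ref{thm:seg}]
Let $F$ consist of all letters and all substrings, of length at most $\mu$, of powers of phrases of patterns in $\D$. Then $|F|=O(\mu^3)$.

No anchor's span contains another's, so the anchors of $w$ have strictly increasing starts and ends. Cut $w$ at their starts. Let $v_0$ be the possibly empty piece before the first cut, with a special label $a_0$. For $t\ge1$, let $v_t$ be the piece that begins at the $t$-th anchor, and let $a_t$ be the name of that anchor's pattern. This gives (a).

Each family in Lemma~\ref{lem:nested} contains at most one anchor. So the anchors of $w_1aw_2$, and also those of $w_1w_2$, are the anchors of $w_1$, then at most $36$ others, then the anchors of $w_2$. This gives (b).

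In $u$, the pattern of an anchor is not in $\D$, so it occurs fewer than $(\log\mu+1)P$ times. Distinct patterns of $u$ have distinct names, which bounds the multiplicity of each label. Finally, remove the first letter of a nonempty piece $v_t$. The rest contains no anchor. Hence all patterns in it belong to $\D$, since a minimal one outside $\D$ would be an anchor. Lemma~\ref{lem:cover} gives $\|v_t\|_F=O(\log^2\mu)$, which proves (c).
\end{proof}

\section{Deterministic protocol for document exchange}\label{sec:prot}

The message is a concatenation of parts, which Bob decodes in order. Anything that he learns exactly is determined by $x$, so Alice can use it in later parts. To \emph{reconcile} a map means to apply Theorem~\ref{thm:rec}(b) to it, simultaneously for all blocks.

Each block $i$ will have a set $F_i$ from Theorem~\ref{thm:seg}. We say that Bob is \emph{$K$-ready} if the following hold.
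\begin{itemize}
\item Both parties know the sets $F_i$, and the cut positions of a partition of each block into nonempty \emph{segments}.
\item Every segment $u$ of block $i$ satisfies $\|u\|_{F_i}\le K$.
\item Bob has a guess for each segment, and all but $O(k)$ of the guesses are correct.
\end{itemize}

\subsection{Stage I: the order of the segments}

Consider a sequence that begins with a unique start symbol. The \emph{successor list} of a symbol $\gamma$ lists, in order, the symbols that immediately follow the occurrences of $\gamma$. These lists determine the sequence: begin at the start symbol, and on the $j$-th visit to $\gamma$ move to the $j$-th entry of its list, stopping if there is none. Replacing $O(1)$ consecutive terms of the sequence by $O(1)$ terms changes only $O(1)$ lists, each by $O(1)$ edits.

\begin{construction}[Stage I]\label{con:one}
The following steps are done for every block $i$. The letter $w$ denotes the argument of a map.
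\begin{enumerate}
\item Use Theorem~\ref{thm:seg} with $\mu=m$. Alice sends $\sigma_i=\sigma(x_i)$, and the parties reconcile $\Psi_{\sigma_i}$. They obtain $F_i$ and $\seg_i$.

\item Form $\alpha(w)$ from $\seg_i(w)$ by replacing each $(a_t,v_t)$ with $(a_t,\name_{\sigma_i}(v_t),|v_t|)$ and prepending a start symbol. Reconcile the set of adjacent pairs of $\alpha(w)$.

\item Bob now knows the symbols $\gamma$ of $\alpha(x_i)$. Each has at most $T(m)$ distinct successors, which we number from $1$. Let $\mu$ be the least power of two above $T(m)$. Form $r_\gamma(w)$ from the successor list of $\gamma$ in $\alpha(w)$ by replacing each entry with its number, or with $0$ if it has none, and truncating to length $\mu$. From here on use Theorem~\ref{thm:seg} with this $\mu$. Reconcile the set of pairs $(\gamma,\sigma(r_\gamma(w)))$. The parties obtain $\sigma_\gamma=\sigma(r_\gamma(x_i))$.

\item Reconcile $\bigcup_\gamma\{\gamma\}\times\Psi_{\sigma_\gamma}(r_\gamma(w))$. The parties obtain $F_\gamma$ and $\seg_\gamma$ for every $\gamma$.

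\item Form $\beta_\gamma(w)$ from $\seg_\gamma(r_\gamma(w))$ as follows. Replace each word $v_t$ with its shortest factorization, written as indices into $F_\gamma$, or with a dummy if $\|v_t\|_{F_\gamma}>K(\mu)$. Prepend a start symbol. Reconcile the set of triples $(\gamma,\zeta,L)$, where $\zeta$ has a nonempty successor list in $\beta_\gamma(w)$ and $L$ is that list truncated to length $T(\mu)$.

\item Apply Theorem~\ref{thm:rec}(a) to the set of pairs $(v,j)$ with $j\geq1$ such that $v$ occurs at least $j$ times among the words of $\seg_i(w)$. Bob obtains a placement $(w_i)$.
\end{enumerate}
\end{construction}

\begin{lemma}\label{lem:one}
Stage I uses $O(k\lambda)$ bits and makes Bob $\lambda^3$-ready.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:seg}(b), one edit to $w$ changes $O(1)$ consecutive terms of $\seg_i(w)$ and of $\alpha(w)$. So the maps in steps 2 and 6 are Lipschitz. The edit also changes only $O(1)$ of the words $r_\gamma(w)$, each by $O(1)$ edits; truncation at most doubles the number of edits. So the maps in steps 3 and 4 are Lipschitz. Applying Theorem~\ref{thm:seg}(b) again shows that the edit changes $O(1)$ triples in step 5.

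The features in steps 1 to 4 have $O(\lambda)$ bits. Since $\mu=O(\lambda^4)$, those in step 5 have
\[
O(\lambda)+O\bigl(T(\mu)K(\mu)\log\mu\bigr)=O(\lambda+\log^7\lambda)=O(\lambda)
\]
bits. Thus each step costs $O(k\lambda)$ bits.

For $w=x_i$, Theorem~\ref{thm:seg}(c) shows that no list is truncated and no dummy is used. Bob therefore recovers in turn every $\beta_\gamma(x_i)$, every $r_\gamma(x_i)$, and $\alpha(x_i)$. The segments are the nonempty words of $\seg_i(x_i)$. He knows their names, lengths and order, and each satisfies $\|\cdot\|_{F_i}\le K(m)\le\lambda^3$.

For a segment with name $a$, Bob guesses the most frequent word of name $a$ in $\seg_i(w_i)$, if one exists. Let the true word occur $t$ times in $\seg_i(x_i)$ and $t'$ times in $\seg_i(w_i)$. If the guess is wrong, the guessed word occurs at least $t'$ times in $\seg_i(w_i)$ and never in $\seg_i(x_i)$. So whenever the guess is wrong or missing, the two feature sets of step 6 differ in at least $\max(t-t',0)+t'\ge t$ features whose word has name $a$. Hence only $O(k)$ segments lack a correct guess.
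\end{proof}

\subsection{Splitting one segment}

Put
\[
B=\lceil\lambda^{1/4}\rceil,\qquad S=\lceil\lambda^{3/4}\rceil,\qquad \kappa=\lceil7\lambda/S\rceil .
\]
Fix a segment $u$ of block $i$. Write $F=F_i$ and $\|\cdot\|=\|\cdot\|_F$, and assume $\|u\|\le\lambda^3$. Positions are measured from the start of $u$. For an integer $z>0$, let $\pi(z)$ be the largest power of two dividing $z$.

\paragraph{Children.} Let $0=p_0<\dots<p_{\|u\|}=|u|$ be the breakpoints of a shortest factorization of $u$, and let $g=\max(3,\lceil\|u\|/B\rceil)$. For each positive multiple $t$ of $g$ with $t+2<\|u\|$, cut $u$ at the point $z\in\{p_t,\dots,p_{t+2}\}$ with the largest $\pi(z)$. Call $[p_t,p_{t+2})$ the \emph{witness} of this cut. The word in the witness is not in $F$, because the factorization is shortest. The witness lies inside $[z-\pi(z),z+\pi(z))$, because both $z\pm\pi(z)$ are multiples of $2\pi(z)$.

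The cuts divide $u$ into at most $B$ nonempty \emph{children}. Each satisfies
\begin{equation}\label{eq:shrink}
\|\cdot\|\le g+2\le\|u\|/B+5 .
\end{equation}
The \emph{value} of a child $[z,z')$ is $(z,z',u[z,z'))$. Its \emph{extent} is the union of the child and the witnesses of the cuts at its ends. The odd-numbered children have disjoint extents, and so do the even-numbered ones.

\begin{definition}
A \emph{reading} of a word $v$ with \emph{shift} $s$ consists of integers $0\le z<z'\le|u|$ and an interval $I$ of $v$ containing $[z+s,z'+s)$, subject to the following condition. For each $\zeta\in\{z,z'\}\setminus\{0,|u|\}$, the word of $v$ in
\[
I\cap\bigl[\zeta+s-\pi(\zeta),\ \zeta+s+\pi(\zeta)\bigr)
\]
is not in $F$. The \emph{value} of the reading is $(z,z',v[z+s,z'+s))$.
\end{definition}

The condition forces a breakpoint of a shortest factorization of $v$ to lie at distance less than $\pi(\zeta)$ from $\zeta+s$. Given the breakpoint, $s$ and $\pi(\zeta)$, at most one $\zeta$ is possible, and $\pi(\zeta)$ takes at most $\lambda$ values. So the readings with a given shift have at most $(2+\lambda\|v\|)^2$ distinct values.

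Let $f$ be a function on values. A word $u'$ is \emph{deceptive} for $f$ if $\|u'\|\le\lambda^3+4B$ and there are distinct values $\xi,\xi'$ with $f(\xi)=f(\xi')$, where $\xi$ is the value of a child of $u$ and $\xi'$ is the value of a reading of $u'$ with shift at most $2B$ in absolute value. For a given $u'$, the number of pairs $(\xi,\xi')$ to consider is at most
\begin{equation}\label{eq:pairs}
B(4B+1)\bigl(2+\lambda(\lambda^3+4B)\bigr)^2\le\lambda^9 .
\end{equation}

\paragraph{The local decoder.} The decoder knows $F$, $|u|$, the number of children, two functions $f_1,f_2$, and the images of each child's value under both. On input $v$, it outputs nothing if $\|v\|>\lambda^3+2B$. Otherwise it assigns readings of $v$ to as many children as possible, subject to three rules:
\begin{itemize}
\item each shift is at most $B$ in absolute value;
\item the value of the reading agrees with the value of the child under both $f_1$ and $f_2$;
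\item the intervals $I$ assigned to children of the same parity are disjoint and in order.
\end{itemize}
This is a dynamic program for each parity. The decoder outputs the values of these readings. Let $\delta(v)$ be the number of children that receive no output.

\begin{lemma}\label{lem:dec}
For every $v$ we have $\delta(v)\le2\,\ED(u,v)$. If $u'$ is not deceptive for $f_1$, or is not deceptive for $f_2$, then at most $2\,\ED(v,u')$ outputs are wrong.
\end{lemma}

\begin{proof}
There are at most $B$ children, so each claim is trivial when its edit distance $e$ exceeds $B$. Assume $e\le B$.

For the first claim, $\|v\|\le\lambda^3+2B$, and at most $e$ extents of each parity are touched. The copies in $v$ of the untouched extents give readings that obey all three rules.

For the second claim, we may assume that there is some output, so $\|u'\|\le\lambda^3+4B$. At most $e$ assigned intervals of each parity are touched in passing from $v$ to $u'$. Every other assigned reading becomes a reading of $u'$ with the same value and with shift at most $2B$ in absolute value. If that value were wrong, $u'$ would be deceptive for both functions.
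\end{proof}

\subsection{Stage II: refining all segments}

Suppose Bob is $K$-ready with $K\le\lambda^3$. Let the segments be $u_j=x[l_j,l_{j+1})$ for $j=1,\dots,J$. Pad $x$ with zeros on both sides and put $u_j^s=x[l_j+s,l_{j+1}+s)$. We choose two functions $f_1,f_2$ for each segment.

\paragraph{Small shifts.} Call a word \emph{close} to $u_j$ if it has length $|u_j|$ and is a substring of $\alpha u_j\beta$ for some $\alpha,\beta\in\bit^{2S}$. There are at most $2^{2S+2}$ close words. For a random $(2,3S)$-hash, \eqref{eq:pairs} bounds the probability that some close word is deceptive by $2^{2S+2}\lambda^9\cdot2^{1-3S}<1$. Let $f_1$ be the first such hash for which no close word is deceptive. It depends only on $u_j$ and $F_i$, and exhaustive search finds it in time $\poly(m)$.

\paragraph{Large shifts.} Block $i$ has one seed, which specifies a $(2,14\lambda)$-hash $H_i$ and a $(2\kappa,3S)$-hash $G_i$. For a segment $j$ of block $i$, put $f_2(\xi)=G_i(l_j\bmod m,\ \xi)$.

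For an integer $s$, let $\mathcal M_i(s)$ be the ordered list of segments $j$ of block $i$ such that $u_j^{s'}\ne u_j$ whenever $|s'-s|\le S$. Call $j$ \emph{risky at $s$} if $u_j^{s'}$ is deceptive for $f_2$ for some $s'$ with $|s'-s|\le S$. Call $s$ \emph{bad} for block $i$ if one of the following holds.
\begin{enumerate}[label=(B\arabic*)]
\item Some segment $j$ of the block has $u_j^s\ne u_j$ and $H_i(u_j^s)=H_i(u_j)$.
\item Some stretch of at most $\kappa B$ consecutive members of $\mathcal M_i(s)$ contains $\kappa$ members that are risky at $s$.
\end{enumerate}
The probability of (B1) is at most $2m^{-13}$. The list $\mathcal M_i(s)$ does not depend on the seed, and different segments give different inputs to $G_i$. So by \eqref{eq:pairs} the probability of (B2) is at most
\[
m\binom{\kappa B}{\kappa}\bigl((2S+1)\lambda^9\bigr)^\kappa\cdot2\cdot2^{-3S\kappa}\le2m\cdot2^{-2S\kappa}\le2m^{-13}.
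\]
Let $\mathcal B(i,q)$ be the event that $q-l_j$ is bad for block $i$ for some segment $j$ of the block. Its probability is at most $4m^{-12}\le m^{-10}$, so Lemma~\ref{lem:chain} applies.

\begin{construction}[One level of Stage II]\label{con:two}
The \emph{record} of a segment $u_j$ in block $i$ consists of its number of children, the seed of $f_1$, the images of its children's values under $f_1$ and $f_2$, and $H_i(u_j)$. It has $O(\lambda+BS)=O(\lambda)$ bits.

Alice:
\begin{enumerate}
\item Choose the block seeds by Lemma~\ref{lem:chain} for the events $\mathcal B(i,q)$, and send them.
\item Send a Hamming sketch, for $O(k)$ errors, of the vector of records.
\item Send a Hamming sketch, for $O(k)$ errors, of the $n$-bit vector that marks the starts of all children.
\end{enumerate}

Bob:
\begin{enumerate}
\item Compute the record of each guess, using a dummy if the guess is missing or invalid. Correct these records with the first sketch.
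\item By dynamic programming, find a factorization $y=v_1\cdots v_J$ that minimizes
\[
\sum_j\Bigl(\delta_j(v_j)+\bigl||v_j|-|u_j|\bigr|+\mathbf1\bigl[\,|v_j|=|u_j|\text{ and }H_i(v_j)\ne H_i(u_j)\,\bigr]\Bigr).
\]
Here $i$ is the block of segment $j$, and $\delta_j$ belongs to its local decoder.
\item Run the local decoder of each segment $j$ on $v_j$. Correct the resulting starts with the second sketch. The children are the new segments, and the decoded words are the new guesses.
\end{enumerate}
\end{construction}

\subsection{Analysis}

\begin{lemma}\label{lem:two}
If Bob is $K$-ready with $K\le\lambda^3$, then Construction~\ref{con:two} uses $O(k\lambda)$ bits and makes him $(K/B+5)$-ready.
\end{lemma}

\begin{proof}
Both sketched vectors have at most $n$ coordinates, so the cost follows from Lemma~\ref{lem:ham}. A correct guess gives a correct record, so Bob recovers all records. By \eqref{eq:shrink}, it remains to show that only $O(k)$ children receive a wrong output or none.

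The factorization of $y$ induced by $u_1\cdots u_J$ has cost at most $4k$, by Lemma~\ref{lem:dec}. So Bob's factorization also has cost at most $4k$. It induces a factorization $x=u_1'\cdots u_J'$ with $\sum_j\ED(v_j,u_j')\le k$. Let $u_j'$ start at $q_j$, and put $s_j=q_j-l_j$. Then $s_1=0$ and
\begin{equation}\label{eq:var}
\sum_j|s_{j+1}-s_j|\le\sum_j\bigl||u_j'|-|u_j|\bigr|\le5k .
\end{equation}
One of the words $u_j'$ and $u_j^{s_j}$ is a prefix of the other. Therefore
\begin{equation}\label{eq:shadow}
\sum_j\ED(v_j,u_j^{s_j})\le6k .
\end{equation}

Call segment $j$ \emph{unsafe} if $u_j^{s_j}$ is deceptive for both of its functions. By Lemma~\ref{lem:dec} and \eqref{eq:shadow}, the other segments have at most $4k+12k$ missing or wrong outputs in total. We show that the unsafe segments have $O(k)$ children.

If $k\le S/3$, then $|s_j|\le2S$ for all $j$. So $u_j^{s_j}$ is close to $u_j$, and no segment is unsafe. From now on assume $k>S/3$. Then $N\le1+kM/m=O(k/S)$.

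Discard each block $i$ that has a segment $j$ for which $\mathcal B(i,q_j)$ occurs. The $q_j$ do not decrease, so taking one such event per discarded block gives a chain. Thus the discarded blocks contain at most $k$ bits, and at most $k$ children.

In the remaining blocks no $s_j$ is bad. If $u_j^{s_j}\ne u_j$, then either $v_j\ne u_j^{s_j}$, or else the failure of (B1) shows that $j$ contributes to Bob's cost. Hence at most $10k$ of the remaining segments have $u_j^{s_j}\ne u_j$.

Divide the segments of each remaining block $i$ greedily into \emph{phases}. A phase that begins with shift $s$ continues as long as $|s_j-s|\le S$. By \eqref{eq:var} there are at most $N+5k/S=O(k/S)$ phases. Consider one phase, with initial shift $s$.
\begin{itemize}
\item If a segment $j$ of the phase is not in $\mathcal M_i(s)$, then $u_j=u_j^{s'}$ for some $s'$ with $|s'-s_j|\le2S$. So $u_j^{s_j}$ is close to $u_j$, and $j$ is not unsafe.
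\item The other segments of the phase, say $t$ of them, are consecutive in $\mathcal M_i(s)$, and all have $u_j^{s_j}\ne u_j$. Each unsafe one is risky at $s$. Since (B2) fails, at most $\kappa\lceil t/(\kappa B)\rceil\le t/B+\kappa$ of them are unsafe.
\end{itemize}
Summing over the phases gives at most $10k/B+O(\kappa k/S)$ unsafe segments. Each has at most $B$ children, and $B\kappa=O(S)$. So they have $O(k)$ children in total.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run Stage I, and then twelve levels of Stage II. By Lemmas~\ref{lem:one} and~\ref{lem:two}, Bob is then $K$-ready with
\[
K\le\lambda^3/B^{12}+5(1+B^{-1}+B^{-2}+\cdots)\le11 .
\]
Each segment of block $i$ is now described by at most $11$ indices into $F_i$, that is, by $O(\lambda)$ bits. Bob's guesses give him all but $O(k)$ of these descriptions. One more Hamming sketch lets him correct them and output $x$.

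The message has a constant number of parts, each of $O(k\lambda)=O(k\log\frac nk)$ bits. Every exhaustive search ranges over $\poly(m)$ objects, every dynamic program has $\poly(n)$ states, and $m\le(2n/k)^{C_0}$. So both parties run in deterministic time $\poly(n)$.
\end{proof}

\section{Explicit binary codes for edit errors}\label{sec:code}

We use the reduction from sketches to codes given in \cite{CJLW,Hae}.

\begin{proof}[Proof of Theorem~\ref{thm:code}]
Let $z$ be the sketch of the message $x$ for $2k$ edits, padded to a fixed length $O(k\log\frac nk)$. If $2k>n/2$, take $z=x$. By Theorem~\ref{thm:SZ}, after further padding we can encode $z$ as a word $\tilde z$ of length $O(k\log\frac nk)$ that is protected against $2k$ edits. The codeword is $x\tilde z$.

A received word has the form $x'z'$ with $\ED(x,x')+\ED(\tilde z,z')\le k$. In particular $||x'|-n|\le k$. So its first $n$ bits are within distance $2k$ of $x$, and the remaining bits are within distance $2k$ of $\tilde z$. Decode $z$ from the second part, and then run Bob's algorithm on the first part.
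\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
For $n\ge1/\eps$, take $k=\lceil2\eps n\rceil$ in Theorem~\ref{thm:code}. The codeword length is $n(1+O(\eps\log\frac1\eps))$, which is at most $2n$ for small $\eps$. So the code corrects an $\eps$ fraction of errors.
\end{proof}

\section{Discussions and open problems}\label{sec:open}

Theorems~\ref{thm:main} and~\ref{thm:code} determine, up to constant factors, the sketch size and the redundancy achievable in deterministic polynomial time for binary strings. Three questions remain.

Our running time is a polynomial of large degree, and we do not know whether the optimal sketch size can be achieved in near-linear time. Our constant factor is also large; it would be interesting to approach the Gilbert--Varshamov constant for growing $k$, as \cite{BWHV,GSY,XC} do for fixed $k$. Finally, writing letters in binary extends the protocol to any fixed alphabet, but we do not treat alphabets that grow with $n$. The enumeration of close words in Stage II is the main step that relies on a small alphabet.

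\end{document}
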